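\documentclass[a4paper,leqno]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{recall}[theorem]{Recall}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hd}{\mathcal{H}^{d}}
\newcommand{\Ln}{\mathcal{L}^{n}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\dx}{\,\mathrm{d}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
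\newcommand{\ang}[1]{\langle#1\rangle}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\supp}{supp}

\title{On minimal entropy conditions for multidimensional\\ scalar balance laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every space dimension, a bounded weak solution of a scalar balance law with smooth nonlinear flux is a Kruzhkov solution as soon as it dissipates the convex entropies of a fixed finite-dimensional space and its jumps satisfy Oleinik's chord condition. For the Burgers equation this space consists of polynomials of bounded degree. Neither regularity nor a kinetic formulation is assumed: both are derived, together with Vol'pert's chain rule. In particular, finitely many entropy identities force a solution with bounded source to be isentropic and H\"older continuous.
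\end{abstract}

\tableofcontents

\section{Introduction}

We ask how many entropies are needed to recognize the admissible solutions of the balance law
\begin{equation}\label{eq:cl}
\partial_t u+\ddiv_x f(u)=g\qquad\text{in }\mathcal D'(\Omega).
\end{equation}
Here $\Omega\subset\R\times\R^d$ is open, $u:\Omega\to[0,1]$ is measurable, $f\in C^\infty([0,1];\R^d)$ and $g\in L^1_{\rm loc}(\Omega)$. We write $n\defeq d+1$, $z=(t,x)$, $F(v)\defeq(v,f(v))$ and $a\defeq F'$. The \emph{dissipation} of an entropy $\eta\in C^2([0,1])$ is the distribution
\begin{equation}\label{eq:mu}
\mu_\eta\defeq\eta'(u)g-\ddiv_z Q_\eta(u),\qquad Q_\eta(v)\defeq\int_0^v\eta'(s)a(s)\dx s .
\end{equation}
It vanishes when $\eta$ is affine. The solution is an \emph{entropy solution}, in the sense of Kruzhkov~\cite{Kru}, if $\mu_\eta\ge0$ for every convex $\eta$. It is \emph{isentropic} if $\mu_\eta=0$ for every $\eta$.

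In one space dimension most of these conditions are redundant. If $f$ is strictly convex and $g=0$, the inequality for a single strictly convex entropy implies all the others. This was proved by Panov~\cite{Pan94} and by De Lellis, Otto and Westdickenberg~\cite{DOW04}; see also~\cite{KV,CC}. Cheng~\cite{Cheng} obtained uniqueness under a reduced set of entropy conditions for concave-convex fluxes. For continuous solutions with bounded source no entropy condition is needed at all, since they are isentropic~\cite{Daf,ABC}. These arguments use the Hamilton--Jacobi potential or the ordering of curves on the line, and neither is available when $d\ge2$.

In several dimensions the theory starts from the whole family of entropies, which is encoded in the kinetic formulation~\cite{LPT}
\begin{equation}\label{eq:kin}
a(v)\cdot\nabla_z\one_{\{0<v<u(z)\}}=\partial_v m+g\,\delta_{\{v=u(z)\}},
\end{equation}
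where $m$ is a Radon measure. The structure theorem of~\cite{DOW03} and the oscillation estimates of~\cite{Sil,Mar} all take~\eqref{eq:kin} as their starting point. Likewise, Ancona, Caravenna, Cliffe and Marconi~\cite{ACCM} prove H\"older regularity for solutions with bounded source which are assumed to be continuous and to conserve every entropy. To our knowledge, no reduction to a finite-dimensional family of entropies was known for bounded weak solutions when $d\ge2$.

The model for such a reduction is Vol'pert's theory of $BV$ solutions~\cite{Vol}. A point $z$ belongs to the \emph{jump set} $J_u$ if there are $u^-<u^+$ and a unit vector $\nu$ such that $u(z+r\,\cdot)$ converges in $L^1_{\rm loc}$, as $r\to0$, to the function equal to $u^\pm$ on $\{\pm y\cdot\nu>0\}$. Oleinik's \emph{chord condition} at $z$ is
\begin{equation}\label{eq:chord}
\sigma(v)\defeq\nu\cdot\big(F(v)-F(u^-)\big)\ge0\qquad\text{for all }v\in[u^-,u^+].
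\end{equation}
By the chain rule, a $BV$ solution is an entropy solution exactly when~\eqref{eq:chord} holds $\Hd$-a.e.\ on $J_u$. For a merely bounded solution this criterion is false. We show that it becomes true once finitely many entropy dissipations are under control.

\begin{assumption}\label{ass}
There is $\ell\in\N$ such that $a(v),a'(v),\dots,a^{(\ell)}(v)$ span $\R^n$ for every $v\in[0,1]$.
\end{assumption}

For smooth fluxes this follows from the $\alpha$-nonlinearity condition of~\cite{LPT,ACCM}, with $\ell=\lfloor1/\alpha\rfloor$. Indeed, a zero of order $j$ of $\xi\cdot a$ produces sublevel sets of length at least $c\delta^{1/j}$.

\begin{definition}\label{def:adm}
For $N\in\N$, let $\E_N$ be the finite-dimensional space of entropies $\eta$ such that
\[
\eta'=P_0+P_1f_1'+\dots+P_df_d'
\]
for some polynomials $P_0,\dots,P_d$ of degree at most $N$. A solution of~\eqref{eq:cl} is \emph{$N$-admissible} if $\mu_\eta\ge0$ for every $\eta\in\E_N$ which is convex on $[0,1]$.
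\end{definition}

The Burgers flux $f(u)=\big(\frac{u^2}2,\dots,\frac{u^{d+1}}{d+1}\big)$ satisfies Assumption~\ref{ass} with $\ell=d$. In that case $\E_N$ is the space of polynomials of degree at most $N+d+1$.

Our main theorem is the following characterization.

\begin{theorem}\label{thm:main}
Let $f$ satisfy Assumption~\ref{ass}. There is $N\in\N$, depending only on $f$, such that a solution $u:\Omega\to[0,1]$ of~\eqref{eq:cl}, with $g\in L^1_{\rm loc}(\Omega)$, is an entropy solution if and only if it is $N$-admissible and the chord condition~\eqref{eq:chord} holds at $\Hd$-a.e.\ point of $J_u$.
\end{theorem}

When $d\ge2$, no finite-dimensional space of entropies makes the chord condition superfluous, and $d-1$ entropies are never enough even in its presence; see Proposition~\ref{prop:sharp}. Theorem~\ref{thm:main} is a consequence of a chain rule which does not require the chord condition. We write $\mu\defeq\mu_{v^2/2}$.

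\begin{theorem}\label{thm:chain}
Let $f$ satisfy Assumption~\ref{ass}. There is $N\in\N$, depending only on $f$, such that every $N$-admissible solution has the following properties.
\begin{enumerate}
\item[(i)] For every $\eta\in C^2([0,1])$ the distribution $\mu_\eta$ is a Radon measure, with $|\mu_\eta|\le2\norm{\eta''}_{L^\infty}\mu$. The kinetic formulation~\eqref{eq:kin} holds with a signed Radon measure $m$.
\item[(ii)] The set $J_u$ is countably $\Hd$-rectifiable, and $\mu$-a.e.\ point of $\Omega\setminus J_u$ is a Lebesgue point of $u$.
\item[(iii)] If $\tilde u$ denotes the Lebesgue value of $u$, then for every $\eta\in C^2([0,1])$
\begin{equation}\label{eq:chain}
\mu_\eta=\eta''(\tilde u)\,\mu\res(\Omega\setminus J_u)+\Big(\int_{u^-}^{u^+}\eta''(v)\sigma(v)\dx v\Big)\Hd\res J_u .
\end{equation}
\end{enumerate}
\end{theorem}

For solutions without jumps we obtain a multidimensional substitute for the results of~\cite{Daf,ABC}.

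\begin{corollary}\label{cor}
Let $f$ and $N$ be as in Theorem~\ref{thm:chain}, and let $u:\Omega\to[0,1]$ solve~\eqref{eq:cl}.
\begin{enumerate}
\item[(i)] If $u$ is continuous and $N$-admissible, then it is an entropy solution.
\item[(ii)] If $\mu_\eta=0$ for the finitely many elements $\eta$ of a basis of $\E_N$, then $u$ is isentropic. If moreover $g$ is bounded, then $u$ has a locally H\"older continuous representative.
\end{enumerate}
\end{corollary}

Thus, for smooth fluxes, both hypotheses of~\cite{ACCM}, continuity and isentropy, follow from finitely many identities.

\begin{remark}
The integer $N$ comes from a compactness argument and is not explicit. Also, $N$-admissibility is a positivity condition on finitely many distributions, but it is not a finite list of scalar inequalities. For the Burgers flux with $N+d-1=2k$, let $\mu_j$ be the dissipation corresponding to $\eta''=v^j$. By the Markov--Luk\'acs theorem, the condition says that the matrices $(\mu_{i+j})_{0\le i,j\le k}$ and $(\mu_{i+j+1}-\mu_{i+j+2})_{0\le i,j<k}$ are positive semidefinite.
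\end{remark}

The difficulty is that $\E_N$ gives access to only finitely many $v$-moments of~\eqref{eq:kin}. Velocity averaging then controls the oscillation of $u$ only up to an error which depends on $N$. We remove this error by rescaling the values of $u$ and iterating. The rescaled solutions are not uniformly bounded, but a Moser iteration bounds their moments up to order $N$ with a constant independent of $N$. This leads to an $L^p$ oscillation estimate in which $p$ stays fixed as $N$ grows. Away from the jumps, the estimate kills all centered $v$-moments of the dissipation of order at least $p-2$. For $N\ge2p$, positivity then kills the remaining ones, except the mass.

Several ingredients are borrowed. The gain of integrability comes from Serre's inequality~\cite{Ser18,Ser19}, applied to tensors of the type introduced by Serre and Silvestre~\cite{SS}. The anisotropic scaling is modelled on that of the Burgers equation, see~\cite{Sil}. Chains of characteristics at ordered levels are used as in~\cite{Mar,ACCM}, and the blow-up at the jumps follows~\cite{DOW03}.

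\medskip
The rest of the paper has three sections.

Section~\ref{S:planar} treats two-valued planar solutions, for which everything is explicit. They show that both conditions in Theorem~\ref{thm:main} are needed.

Section~\ref{S:osc} contains the iteration. Its outcome is the oscillation estimate of Proposition~\ref{prop:osc}.

Section~\ref{S:chain} identifies the dissipation of an arbitrary entropy, and proves Theorems~\ref{thm:main} and~\ref{thm:chain} and Corollary~\ref{cor}.

\medskip
Unless stated otherwise, $c$ and $C$ are positive constants depending only on $f$.

\begin{table}[h]
\centering
\begin{tabular}{l|r}
\hline
\textbf{Object}&\textbf{Symbol}\\
\hline
Space-time flux and velocity & $F$, $a$\\
Entropy flux and dissipation, see~\eqref{eq:mu} & $Q_\eta$, $\mu_\eta$\\
Dissipation of $v^2/2$ & $\mu$\\
Chord function of a jump, see~\eqref{eq:chord} & $\sigma$\\
Open ball in $\R^n$, centered at $0$ if $z$ is omitted & $B_r(z)$\\
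Average and mean oscillation of $u$ on $B_r(z)$ & $u_{z,r}$, $\beta(z,r)$\\
The number $\max\{1,|s|\}$ & $\ang{s}$\\
Scaling matrix and rescaled velocity, see~\eqref{eq:M} and~\eqref{eq:b} & $M_{k,h}$, $b_{k,h}$\\
Control measure, density ratio and potential, see~\eqref{eq:lambda} and~\eqref{eq:Phi} & $\lambda$, $\Theta$, $\Phi_\lambda$\\
\hline
\end{tabular}
\caption{List of Symbols}
\end{table}

\section{Planar Case}\label{S:planar}

Let $0\le u^-<u^+\le1$, let $\nu$ be a unit vector orthogonal to $F(u^+)-F(u^-)$, and let $E\subset\R$ be measurable. Then
\begin{equation}\label{eq:planar}
u(z)\defeq u^-+(u^+-u^-)\one_E(\nu\cdot z)
\end{equation}
solves~\eqref{eq:cl} with $g=0$. The function $\sigma$ in~\eqref{eq:chord} vanishes at $u^\pm$, so an integration by parts gives
\begin{equation}\label{eq:planarmu}
\mu_\eta=\Big(\int_{u^-}^{u^+}\eta''\sigma\dx v\Big)\,\one_E'(\nu\cdot z).
\end{equation}

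\begin{proposition}\label{prop:sharp}
Let $d\ge2$, let $g=0$, and let $f$ satisfy Assumption~\ref{ass}.
\begin{enumerate}
\item[(i)] For every finite-dimensional space $V\subset C^2([0,1])$ there is a planar shock which dissipates all convex $\eta\in V$ and violates~\eqref{eq:chord}.
\item[(ii)] For any $\eta_1,\dots,\eta_{d-1}\in C^2([0,1])$ there is a solution with $\mu_{\eta_1}=\dots=\mu_{\eta_{d-1}}=0$ and $J_u=\emptyset$ which is not an entropy solution.
\end{enumerate}
\end{proposition}

The shocks in (i) are the familiar nonclassical ones, see~\cite{LeF}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
\textbf{1.} Fix an interval $[u^-,u^+]$ on which $\xi\cdot f''<0$ for some $\xi\in\R^d$. As $\nu$ ranges over the orthogonal complement of $F(u^+)-F(u^-)$, the functions $\sigma$ form a vector space $X$. By Assumption~\ref{ass} it has dimension $d$, and its nonzero elements have finitely many zeros. The closed cone $X_+$ of nonnegative elements contains a nonzero concave function and differs from $X$. Since $X\setminus\{0\}$ is connected, $X_+$ has a boundary point $\sigma_0\ne0$.

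The functions $\eta''|_{[u^-,u^+]}$, with $\eta\in V$, which are nonnegative and have maximum $1$ form a compact set. On this set $\int\eta''\sigma_0$ has a positive lower bound. Hence every $\sigma\in X\setminus X_+$ close to $\sigma_0$ satisfies $\int\eta''\sigma\ge0$ for all convex $\eta\in V$. Normalizing $\nu$ and taking $E=(0,\infty)$ in~\eqref{eq:planar} proves (i).

\textbf{2.} Take $u^-=0$, $u^+=1$, and a unit vector $\nu\in\R^{d+1}$ orthogonal to the $d$ vectors $F(1)-F(0)$ and $Q_{\eta_i}(1)$. Then $\mu_{\eta_i}=0$ for every choice of $E$. Let $E$ be the union of the gaps of odd generation of the middle-thirds Cantor set. Since $\one_E\notin BV_{\rm loc}$ and $\sigma\not\equiv0$, formula~\eqref{eq:planarmu} shows that $u$ is not an entropy solution.

Outside the Cantor set $\one_E$ is locally constant. Let $s$ be in the Cantor set, and consider the sibling of the interval of generation $j$ which contains $s$. It has length $3^{-j}$ and lies on one side of $s$, within distance $3^{1-j}$. Both $E$ and its complement fill at least $2/9$ of it. Hence $s$ is not a jump point of $\one_E$, and $J_u=\emptyset$.
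\end{proof}

\begin{example}[$2d$ Burgers equation]
Here $\sigma(v)=(v-u^-)(u^+-v)L(v)$ with $L$ affine. Thus~\eqref{eq:chord} is equivalent to Lax's inequalities $\nu\cdot a(u^-)\ge0\ge\nu\cdot a(u^+)$. By Theorem~\ref{thm:main}, these inequalities and the dissipation of convex polynomials of bounded degree characterize the entropy solutions among all weak solutions with values in $[0,1]$.
\end{example}

\section{Oscillation Estimate}\label{S:osc}

We use two known results. The first is Serre's compensated integrability.

\begin{recall}[\cite{Ser18,Ser19}]\label{rec:serre}
Let $S$ be a bounded, compactly supported field of symmetric positive semidefinite $n\times n$ matrices on $\R^n$. If its row-wise divergence $\Div S$ is a finite measure, then
\[
\norm{(\det S)^{1/n}}_{L^{n/(n-1)}}\le C_n|\Div S|(\R^n).
\]
\end{recall}

The second is the classical compactness theorem, which uses all the entropies.

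\begin{recall}[\cite{Pan10}, see also~\cite{LPT}]\label{rec:comp}
Let $I\ni0$ be a compact interval, and let $b\in C(I;\R^n)$ be such that $\{\zeta\cdot b=0\}$ is a null set for every $\zeta\ne0$. Let $w_j:U\to I$ be measurable functions on an open set $U\subset\R^n$. If $\ddiv\int_0^{w_j}\psi b\dx s$ is precompact in $H^{-1}_{\rm loc}(U)$ for every polynomial $\psi$, then $(w_j)$ is precompact in $L^1_{\rm loc}(U)$.
\end{recall}

In~\cite{Pan10} the hypothesis is stated for indicator functions $\psi$ of intervals. It follows from ours, because these are limits of polynomials in $L^1(I)$. We verify the hypothesis by Murat's lemma~\cite{Mur}: a sequence which is locally bounded both as measures and in $W^{-1,r}$, with $r>2$, is precompact in $H^{-1}_{\rm loc}$.

\subsection{Rescaled Solutions}

For $k\in[0,1]$ and $h\in(0,1]$, let $M_{k,h}$ be the symmetric positive definite matrix determined by
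\begin{equation}\label{eq:M}
|M_{k,h}\xi|^2=\sum_{j=0}^\ell h^{2j}|\xi\cdot a^{(j)}(k)|^2 .
\end{equation}
By Assumption~\ref{ass} there are constants $0<c_0\le1\le C_0$ such that
\begin{equation}\label{eq:Mbounds}
c_0h^\ell|\xi|\le|M_{k,h}\xi|\le C_0|\xi| .
\end{equation}
The rescaled velocity is
\begin{equation}\label{eq:b}
b_{k,h}(s)\defeq M_{k,h}^{-1}a(k+hs),\qquad s\in I_{k,h}\defeq\{s:k+hs\in[0,1]\}.
\end{equation}
The interval $I_{k,h}$ contains $0$ and has length at least $1$. The next lemma shows that the rescaled velocities are nonlinear uniformly in $k$ and $h$.

\begin{lemma}\label{lem:b}
Let $b=b_{k,h}$, $s\in I_{k,h}$, $\xi\in\R^n$ and $|\zeta|=1$. Then
\begin{gather}
c\ang{s}^{-\ell}|M_{k,h}\xi|\le|M_{k+hs,h}\xi|\le C\ang{s}^{\ell}|M_{k,h}\xi|,\label{eq:compare}\\
c\ang{s}^{-\ell}\le\Big(\sum_{j=0}^\ell|\zeta\cdot b^{(j)}(s)|^2\Big)^{1/2}\le C\ang{s}^{\ell},\qquad|b^{(\ell+1)}(s)|\le C.\label{eq:jets}
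\end{gather}
Moreover, if $I\subset I_{k,h}$ is an interval of length $\delta\le1$ containing $s$, then
\begin{equation}\label{eq:L2}
\int_I|\zeta\cdot b|^2\ge c\,\delta^{2\ell+1}\ang{s}^{-2\ell}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:b}]
\textbf{1.} For $0\le j\le\ell$, Taylor's formula gives
\[
h^j|\xi\cdot a^{(j)}(k+hs)|\le\sum_{i=j}^\ell|s|^{i-j}h^i|\xi\cdot a^{(i)}(k)|+Ch^{\ell+1}|s|^{\ell+1-j}|\xi| .
\]
Since $h|s|\le1$, the last term is at most $C\ang{s}^\ell|M_{k,h}\xi|$ by~\eqref{eq:Mbounds}. This proves the upper bound in~\eqref{eq:compare}. The lower bound follows by exchanging $k$ and $k+hs$.

\textbf{2.} Set $\xi\defeq M_{k,h}^{-1}\zeta$ and $\phi\defeq\zeta\cdot b$, so that $\phi^{(j)}(s)=h^j\xi\cdot a^{(j)}(k+hs)$. The middle term in~\eqref{eq:jets} equals $A\defeq|M_{k+hs,h}\xi|$. Hence~\eqref{eq:jets} follows from~\eqref{eq:compare} and~\eqref{eq:Mbounds}.

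By~\eqref{eq:Mbounds} we also have $|\phi^{(\ell+1)}|\le Ch^{\ell+1}|\xi|\le CA$. Thus, on $I$, the function $\phi$ differs by at most $CA\delta^{\ell+1}$ from its Taylor polynomial of degree $\ell$ at $s$. By equivalence of norms, the quadratic mean of this polynomial on $I$ is at least $cA\delta^\ell$. This proves~\eqref{eq:L2} when $\delta$ is smaller than a constant. For larger $\delta$, we pass to a subinterval.
\end{proof}

For a function $\psi$ on $I_{k,h}$ we write $G_\psi(s)\defeq\int_0^s\psi\,b_{k,h}$.

\begin{definition}\label{def:approx}
A measurable function $w:B_1\to I_{k,h}$ is an \emph{$N$-approximate solution} for $b=b_{k,h}$ if $\ddiv G_\psi(w)$ is a measure of total variation at most $1/N$ in $B_1$ whenever $\psi(s)$ is $s^j$ or a component of $s^jb(s)$, with $0\le j\le N$.
\end{definition}

Set $\kappa\defeq n/(n-1)$, $L\defeq4\ell+3$ and $q_j\defeq nL+\kappa^j$ for $j\ge0$. Then $q_{j+1}=\kappa(q_j-L)$.

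\begin{lemma}\label{lem:moser}
There is $K\ge1$, independent of $N$, $k$ and $h$, such that every $N$-approximate solution with $\fint_{B_1}|w|^{q_0}\le1$ satisfies
\[
\int_{B_{1/2}}\ang{w}^{q_j}\le K^{q_j}\qquad\text{whenever }q_j\le N .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:moser}]
\textbf{1.} Let $q_j\le N$, and let $i$ be the odd integer with $q_j-2<i+2\ell+1\le q_j$. Then $i\le N$ and $i-2\ell\ge q_j-L$. Consider the symmetric matrix
\[
S(s)\defeq\mathrm{Id}+\int_0^s\tau^i\,b(\tau)\otimes b(\tau)\dx\tau .
\]
The integral is positive semidefinite for both signs of $s$, because $i$ is odd. If $|s|\ge1$, then $|\tau|^i\ge|s|^i/2$ on the interval of length $1/(2i)$ which lies between $0$ and $s$ and has $s$ as an endpoint. Hence~\eqref{eq:jets} and~\eqref{eq:L2} give, for all $s\in I_{k,h}$,
\[
S(s)\ge c\,q_j^{-2\ell-1}\ang{s}^{q_j-L}\,\mathrm{Id},\qquad|S(s)|\le C\ang{s}^{q_j}.
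\]
Each row of $S-\mathrm{Id}$ is one of the fields $G_\psi$ in Definition~\ref{def:approx}. Therefore $|\Div S(w)|(B_1)\le n$.

\textbf{2.} Let $\rho_j\defeq\frac12+2^{-j-1}$ and $X_j\defeq\int_{B_{\rho_j}}\ang{w}^{q_j}$, so that $X_j\ge|B_{1/2}|$. Take $\varphi\in C_c^\infty(B_{\rho_j};[0,1])$ equal to $1$ on $B_{\rho_{j+1}}$, with $|\nabla\varphi|\le C2^j$. Recall~\ref{rec:serre}, applied to $\varphi S(w)$, yields
\[
X_{j+1}^{1/\kappa}\le Cq_j^{2\ell+1}(2^jX_j+1)\le C^{j+1}X_j .
\]
As long as $q_j\le N$, we deduce that
\[
X_j^{\kappa^{-j}}\le X_0\prod_{i\ge0}C^{(i+1)\kappa^{-i}} .
\]
The product converges and $X_0\le2|B_1|$, so the right-hand side is bounded by a constant $K\ge1$. The claim follows, since $\kappa^j\le q_j$.
\end{proof}

We can now show that a fixed number of entropies halves the oscillation, at every amplitude $h$.

\begin{lemma}\label{lem:improve}
There is $N_0\ge2$ with the following property. Let $w$ be an $N_0$-approximate solution for some $b_{k,h}$, with $\fint_{B_1}|w|^{q_0}\le1$. Then there are $\theta\in[1/N_0,1/2]$ and $s\in I_{k,h}$ such that
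\[
D\defeq\theta M_{k,h}^{-1}M_{k+hs,h/2}B_1\subset B_1,\qquad\fint_D|w-s|^{q_0}\le2^{-q_0}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:improve}]
Suppose that for every $N\ge2$ the statement with $N_0=N$ fails for some $k_N$, $h_N$ and $w_N$. Write $b_N$ and $G_\psi^N$ for the corresponding functions. We pass to subsequences without relabelling.

\textbf{1.} The intervals $I_{k_N,h_N}\cap[-2K,2K]$ converge to a compact interval $I\ni0$ of length at least $1$. Where necessary, extend $b_N$ to $[-2K,2K]$ by its Taylor polynomials of degree $\ell$ at the endpoints. By~\eqref{eq:jets}, $b_N$ converges to some $b$ in $C^\ell([-2K,2K])$, and the lower bound in~\eqref{eq:jets} holds for $b$ on $I$. In particular, $\zeta\cdot b$ has finitely many zeros in $I$ for every $\zeta\ne0$. Set $G_\psi(s)\defeq\int_0^s\psi b$.

\textbf{2.} Fix $r<\infty$. If $r\le q_j\le N$, Lemma~\ref{lem:moser} gives
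\[
\int_{B_{1/2}\cap\{|w_N|>2K\}}|w_N|^r\le(2K)^r2^{-q_j}.
\]
Hence this integral tends to $0$ as $N\to\infty$. Let $\hat w_N$ be the projection of $w_N$ onto $I$, and let $\psi$ be a polynomial. Since $|b_N(s)|\le C\ang{s}^\ell$, it follows that
\[
w_N-\hat w_N\to0\quad\text{and}\quad G_\psi^N(w_N)-G_\psi(\hat w_N)\to0\qquad\text{in }L^r(B_{1/2})\text{ for every }r<\infty .
\]
The measures $\ddiv G_\psi^N(w_N)$ tend to $0$ in total variation. By Murat's lemma they tend to $0$ in $H^{-1}_{\rm loc}(B_{1/2})$, and so does $\ddiv G_\psi(\hat w_N)$. By Recall~\ref{rec:comp}, $w_N$ converges in $L^{q_0}_{\rm loc}(B_{1/2})$ to a function $w$ with values in $I$. It satisfies $\ddiv G_\psi(w)=0$ for every polynomial $\psi$, that is,
\begin{equation}\label{eq:free}
b(s)\cdot\nabla\one_{\{w>s\}}=0\quad\text{in }B_{1/2},\qquad\text{for a.e.\ }s\in I.
\end{equation}

\textbf{3.} Let $\underline s$ and $\overline s$ be the limits, as $\rho\to0$, of the essential infimum and supremum of $w$ on $B_\rho$. We claim that they coincide. Otherwise, by Step 1, there are levels $\overline s>s_1>\dots>s_n>\underline s$ at which~\eqref{eq:free} holds and such that the vectors $b(s_i)$ form a basis.

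Write a small vector as $e=\sum t_ib(s_i)$. Moving along $b(s_1),\dots,b(s_n)$ in turn, and using the inclusions $\{w>s_i\}\subset\{w>s_{i+1}\}$, we obtain
\begin{equation}\label{eq:chainchar}
\one_{\{w>s_1\}}(y)\le\one_{\{w>s_n\}}(y+e)\qquad\text{for a.e.\ small }y.
\end{equation}
The set $\{w>s_1\}$ has positive measure in every neighbourhood of $0$. By Fubini's theorem, $w>s_n$ a.e.\ near $0$. This contradicts $s_n>\underline s$ and proves the claim.

\textbf{4.} Choose $s_N\in I_{k_N,h_N}$ converging to $\overline s$, and set $D_N\defeq M_{k_N,h_N}^{-1}M_{k_N+h_Ns_N,h_N/2}B_1$. The support function of $M_{k,h}B_1$ is $|M_{k,h}\xi|$, and halving $h$ changes it by a factor between $2^{-\ell}$ and $1$. Hence~\eqref{eq:compare} gives $B_{1/C}\subset D_N\subset B_C$.

By Step 3 we can fix $\theta\le\frac12$ such that $\theta C<\frac12$ and $|w-\overline s|\le\frac14$ a.e.\ on $B_{\theta C}$. Then $\limsup_N\fint_{\theta D_N}|w_N-s_N|^{q_0}\le4^{-q_0}$. For large $N$ this contradicts the choice of $w_N$.
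\end{proof}

\subsection{Iteration}

The statements in the Introduction are local and invariant under translations and dilations. We may therefore assume from now on that $\overline{B_4}\subset\Omega$, and prove them in $B_1$.

Let $u$ be $N$-admissible. If $\eta\in\E_N$, then $\norm{\eta''}_{L^\infty}v^2/2\pm\eta$ are convex elements of $\E_N$. Thus
\begin{equation}\label{eq:EN}
|\mu_\eta|\le\norm{\eta''}_{L^\infty}\,\mu\qquad\text{for }\eta\in\E_N .
\end{equation}
Define
\begin{equation}\label{eq:lambda}
\lambda\defeq\big(\mu+(1+|g|)\Ln\big)\res B_4,\qquad\Theta(z,r)\defeq\frac{\lambda(B_r(z))}{r^d},\qquad\beta(z,r)\defeq\fint_{B_r(z)}|u-u_{z,r}| .
\end{equation}
For a finite nonnegative measure $\lambda'$ on $\R^n$, set
\begin{equation}\label{eq:Phi}
\Phi_{\lambda'}(z,r)\defeq\sum_{i\ge0}4^{-i}\,\frac{\lambda'(B_{2^ir}(z))}{(2^ir)^d}.
\end{equation}
Note that $\Phi_{\lambda'}(z,2r)\le4\Phi_{\lambda'}(z,r)$. Everything we need from this section is collected in the next proposition.

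\begin{proposition}\label{prop:osc}
There is an integer $p\ge4$, depending only on $f$, such that every $N_0$-admissible solution satisfies
\begin{equation}\label{eq:beta}
\beta(z,r)^{p/2}\le C\Phi_\lambda(z,r)\qquad\text{for }z\in B_2,\ r\le1 .
\end{equation}
Moreover, let $z\in B_1$ and $r\le\frac12$. Suppose that $\lambda=\lambda_1+\lambda_2$, where $\lambda_1,\lambda_2\ge0$ and $\Phi_{\lambda_1}(y,\rho)\le\varepsilon$ for all $y$ and all $\rho\le2r$. Then
\begin{equation}\label{eq:Lp}
\fint_{B_r(z)}|u-u_{z,r}|^p\le C\big(\varepsilon\Phi_{\lambda_1}(z,r)+\Phi_{\lambda_2}(z,r)\big).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:osc}]
\textbf{1.} Fix $z\in B_2$. For $0<T\le1/C_0$, consider
\begin{equation}\label{eq:w}
E\defeq z+TM_{k,h}B_1,\qquad w(y)\defeq\frac{u(z+TM_{k,h}y)-k}{h}.
\end{equation}
By~\eqref{eq:Mbounds}, the ellipsoid $E$ contains $B_{c_0Th^\ell}(z)$ and is contained in $B_{C_0T}(z)$.

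Let $\psi$ be one of the functions in Definition~\ref{def:approx} with $N=N_0$, and let $\eta'(v)=\psi((v-k)/h)$. Then $\eta\in\E_{N_0}$ and $|\eta'|+|\eta''|\le Ch^{-N_0-\ell}$. We have $G_\psi(w)=h^{-1}M_{k,h}^{-1}(Q_\eta(u)-Q_\eta(k))$. A change of variables and~\eqref{eq:EN} give
\[
|\ddiv G_\psi(w)|(B_1)=\frac{|\ddiv Q_\eta(u)|(E)}{hT^d\det M_{k,h}}\le Ch^{-P}\Theta(z,C_0T),\qquad P\defeq N_0+1+(n+1)\ell .
\]
Hence there is $c_1>0$ such that $w$ is an $N_0$-approximate solution whenever $\Theta(z,C_0T)\le c_1h^P$.

\textbf{2.} We claim that there is $\gamma>0$ such that, for $0<r\le R\le1$,
\begin{equation}\label{eq:eps}
\Theta(z,R)\le c_1(r/R)^{P+d}\qquad\Longrightarrow\qquad\beta(z,r)\le C(r/R)^\gamma .
\end{equation}
Let $h_j\defeq2^{-j}$. We construct $T_j$ and $k_j$ such that the corresponding ellipsoid $E_j$ in~\eqref{eq:w} satisfies
\begin{equation}\label{eq:ind}
\fint_{E_j}|u-k_j|^{q_0}\le h_j^{q_0}.
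\end{equation}
We start with $T_0\defeq R/C_0$ and $k_0\defeq0$, and we write $r_j\defeq c_0T_jh_j^\ell$.

Suppose that~\eqref{eq:ind} holds with $T_j\le T_0$, and that $r_j\ge r$. Then $r\le C_0T_j\le R$ and $h_j\ge r/R$, so that
\[
\Theta(z,C_0T_j)\le(R/r)^d\Theta(z,R)\le c_1h_j^P .
\]
By Step 1 and Lemma~\ref{lem:improve}, \eqref{eq:ind} holds at the index $j+1$ for some $k_{j+1}\in[0,1]$ and $T_{j+1}\in[T_j/N_0,T_j/2]$.

Let $j$ be the first index with $r_j<r$. If $j=0$, then~\eqref{eq:eps} is trivial. Otherwise $r\le r_{j-1}\le Cr$. Thus $B_r(z)\subset E_{j-1}$ and $|E_{j-1}|\le Ch_j^{-n\ell}|B_r|$. Since $q_0\ge2n\ell$, we obtain
\[
\beta(z,r)\le2\Big(\fint_{B_r(z)}|u-k_{j-1}|^{q_0}\Big)^{1/q_0}\le Ch_j^{1/2}.
\]
On the other hand, $r>r_j\ge c(2^\ell N_0)^{-j}R$. This proves~\eqref{eq:eps}.

\textbf{3.} Choose $p\ge4$ with $p\gamma\ge2(P+d+2)$. Given $r\le1$, let $i\ge0$ be the first index such that either $2^ir>1$ or $\Theta(z,2^ir)>c_12^{-i(P+d)}$. If $i\ge1$, we apply~\eqref{eq:eps} with $R=2^{i-1}r$. If $i=0$, we use $\beta\le1$. In both cases
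\[
\beta(z,r)^{p/2}\le C4^{-i}2^{-i(P+d)}.
\]
If $\Theta(z,2^ir)>c_12^{-i(P+d)}$, this gives~\eqref{eq:beta}. If instead $2^ir>1$, then $2^{i-1}r\in(\frac12,1]$ and $\Theta(z,2^{i-1}r)\ge c$, because $\lambda\ge\Ln$ on $B_4$. Again~\eqref{eq:beta} follows.

\textbf{4.} Set $\lambda'\defeq\varepsilon\lambda_1+\lambda_2$. For $y\in B_r(z)$ and $\rho\le2r$, estimate~\eqref{eq:beta} and the bound $\beta\le1$ give
\[
\beta(y,\rho)^p\le C\min\{1,\Phi_{\lambda_1}(y,\rho)+\Phi_{\lambda_2}(y,\rho)\}^2\le C\Phi_{\lambda'}(y,\rho).
\]
The average of $\lambda'(B_\rho(y))$ over $y\in B_r(z)$ is at most $(\rho/r)^n\lambda'(B_{2r}(z))$ if $\rho\le r$, by Fubini's theorem. It is at most $\lambda'(B_{2\rho}(z))$ if $\rho\ge r$. Inserting these bounds in~\eqref{eq:Phi}, we get
\[
\fint_{B_r(z)}\Phi_{\lambda'}(y,2^{-j}r)\dx y\le C2^{-j}\Phi_{\lambda'}(z,r)\qquad\text{for }j\ge0 .
\]
Finally, at every Lebesgue point $y\in B_r(z)$,
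\[
|u(y)-u_{z,r}|\le C\beta(z,2r)+C\sum_{j\ge0}\beta(y,2^{-j}r).
\]
Minkowski's inequality now gives~\eqref{eq:Lp}.
\end{proof}

\section{Chain Rule}\label{S:chain}

In this section $u$ is $N$-admissible with $N\ge\max\{N_0,2p\}$. One further lower bound on $N$ will be imposed at the end. We first pass from $\E_N$ to all smooth entropies.

\begin{lemma}\label{lem:measure}
For every $\eta\in C^\infty([0,1])$, the distribution $\mu_\eta$ is a measure in $B_1$, and $|\mu_\eta|\le C\norm{\eta}_{C^p}\lambda$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:measure}]
Assume that $\norm{\eta}_{C^p}\le1$, and let $\phi_r$ be a standard mollifier supported in $B_r$. Fix $z\in B_1$ and $r\le\frac12$, and set $k\defeq u_{z,r}$. Write $\eta=\pi+\varrho$, where $\pi$ is the Taylor polynomial of degree $p-1$ at $k$.

Since $\pi\in\E_N$, we have $|\mu_\pi|\le C\mu$ by~\eqref{eq:EN}. For the remainder, $|\varrho'|\le C$ and $|Q_\varrho(u)-Q_\varrho(k)|\le C|u-k|^p$. Using~\eqref{eq:Lp} with $\lambda_1=0$, we find
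\[
|\mu_\eta*\phi_r|(z)\le C\lambda*\phi_r(z)+\frac Cr\fint_{B_r(z)}|u-k|^p\le\frac Cr\,\Phi_\lambda(z,r).
\]
As $r\to0$, the functions
\[
\frac1r\Phi_\lambda(z,r)=|B_1|\sum_{i\ge0}2^{-i}\frac{\lambda(B_{2^ir}(z))}{|B_{2^ir}|}
\]
converge weakly, as measures, to $2|B_1|\lambda$. The claim follows.
\end{proof}

By the Besicovitch theorem, $\lambda$-a.e.\ $z\in B_1$ is a Lebesgue point, with respect to $\lambda$, of the densities $\mathrm d\mu_\eta/\mathrm d\lambda$ of all monomials $\eta$. Polynomials are dense in $C^p([0,1])$. By Lemma~\ref{lem:measure}, at each such point there is therefore a continuous linear functional $m_z$ on $C^{p-2}([0,1])$ such that
\begin{equation}\label{eq:mz}
\big|\mu_\eta-m_z(\eta'')\lambda\big|(B_r(z))=o\big(\lambda(B_r(z))\big)\qquad\text{for every smooth }\eta .
\end{equation}
The $N$-admissibility of $u$ implies that
\begin{equation}\label{eq:pos}
m_z(\pi^2)\ge0\qquad\text{for every polynomial $\pi$ with }2\deg\pi\le N-1 .
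\end{equation}
At this stage $m_z$ is only a distribution of finite order in $v$. We identify it separately outside and inside the set
\[
Z\defeq\Big\{z\in B_1:\limsup_{r\to0}\Theta(z,r)>0\Big\}.
\]

\subsection{Points of Zero Density}

\begin{lemma}\label{lem:diffuse}
For $\lambda$-a.e.\ $z\in B_1\setminus Z$, either $m_z=0$, or $z$ is a Lebesgue point of $u$ and $m_z$ is a positive multiple of $\delta_{\tilde u(z)}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:diffuse}]
\textbf{1.} By Egorov's theorem, it suffices to treat $\lambda$-a.e.\ point of a compact set $Y\subset B_1\setminus Z$ on which $\Theta(\cdot,r)\to0$ uniformly. Let $\lambda_1\defeq\lambda\res Y$ and $\lambda_2\defeq\lambda-\lambda_1$. A ball which meets $Y$ is contained in a ball of twice the radius centered on $Y$. Hence $\rho^{-d}\sup_y\lambda_1(B_\rho(y))$ is bounded and tends to $0$ with $\rho$, and therefore
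\begin{equation}\label{eq:unif}
\lim_{\rho\to0}\sup_y\Phi_{\lambda_1}(y,\rho)=0 .
\end{equation}
We fix a point $z\in Y$ at which~\eqref{eq:mz} holds, together with
\begin{equation}\label{eq:generic}
\lambda_2(B_r(z))=o\big(\lambda(B_r(z))\big),\qquad\int_{B_r(z)}|u-u_{z,r}|\,|g|=o\big(\lambda(B_r(z))\big).
\end{equation}
These properties hold $\lambda$-a.e.\ in $Y$. For the second one, note that it is true at the common Lebesgue points of $u$ and $g$, because $\lambda\ge\Ln$. It is also true almost everywhere for the singular part of $\lambda$, where $\int_{B_r(z)}|g|=o(\lambda(B_r(z)))$.

\textbf{2.} For $i\in\Z$ let $\Theta_i\defeq\Theta(z,2^{-i})$. The sequence $3^i\Theta_i$ tends to $0$ as $i\to-\infty$. It tends to $\infty$ as $i\to\infty$, since $\Theta_i\ge c2^{-i}$ for $i\ge0$. We call $j$, and also the radius $2^{-j}$, a \emph{record} if $3^i\Theta_i\le3^j\Theta_j$ for all $i\le j$. There are arbitrarily small record radii $r$, and they satisfy
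\begin{equation}\label{eq:record}
\Theta(z,2^ir)\le3^i\Theta(z,r)\qquad\text{for all }i\ge0 .
\end{equation}
In particular, $\lambda(B_{2r}(z))\le C\lambda(B_r(z))$ and $\Phi_\lambda(z,r)\le4\Theta(z,r)$. By~\eqref{eq:generic}, \eqref{eq:record} and dominated convergence in~\eqref{eq:Phi}, we also have $\Phi_{\lambda_2}(z,r)=o(\Theta(z,r))$ along the records. Set $k_r\defeq u_{z,2r}$. Then~\eqref{eq:Lp} and~\eqref{eq:unif} give
\begin{equation}\label{eq:small}
\frac1r\int_{B_{2r}(z)}|u-k_r|^p=o\big(\lambda(B_r(z))\big)\qquad\text{along the records.}
\end{equation}

\textbf{3.} Let $k$ be the limit of $k_r$ along some sequence of records tending to $0$. Fix an integer $j\ge p$ and set $\eta_r(v)\defeq(v-k_r)^j$. Take $\varphi_r\in C_c^\infty(B_{2r}(z);[0,1])$ equal to $1$ on $B_r(z)$, with $|\nabla\varphi_r|\le2/r$. By~\eqref{eq:generic} and~\eqref{eq:small},
\[
\int\varphi_r\dx\mu_{\eta_r}=\int\varphi_r\eta_r'(u)g+\int\nabla\varphi_r\cdot\big(Q_{\eta_r}(u)-Q_{\eta_r}(k_r)\big)=o\big(\lambda(B_r(z))\big).
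\]
Each $\eta_r$ is a combination of finitely many fixed monomials with bounded coefficients. Hence~\eqref{eq:mz} gives $m_z(\eta_r'')\to0$. This shows that the moments $\alpha_i\defeq m_z((v-k)^i)$ vanish for all $i\ge p-2$.

Suppose that $\alpha_i\ne0$ for some $i\ge1$, and take the largest such $i$. Then $\alpha_{2i}=0$ and $2i\le N-1$. By~\eqref{eq:pos},
\[
0\le m_z\big((1+\tau(v-k)^i)^2\big)=\alpha_0+2\tau\alpha_i\qquad\text{for all }\tau\in\R,
\]
which is impossible. Thus $m_z=\alpha_0\delta_k$ on polynomials, and by density on $C^{p-2}([0,1])$. Moreover $\alpha_0\ge0$.

\textbf{4.} Assume that $\alpha_0>0$. Then $k$ is determined by $m_z$, so $k_r\to k$ along all the records. Given $j$, let $j^*$ be the largest record not exceeding $j$. Then $3^i\Theta_i\le3^{j^*}\Theta_{j^*}$ for all $i\le j$, and consequently
\[
\Phi_\lambda(z,2^{-i})\le4\cdot3^{j^*-i}\Theta_{j^*}\qquad\text{for all }i\le j .
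\]
By~\eqref{eq:beta},
\[
\fint_{B_{2^{-j}}(z)}|u-u_{z,2^{1-j^*}}|\le C\sum_{i=j^*-1}^j\beta(z,2^{-i})\le C\Theta_{j^*}^{2/p}.
\]
As $j\to\infty$ we have $j^*\to\infty$, and $\Theta_{j^*}\to0$ because $z\notin Z$. Hence $z$ is a Lebesgue point and $\tilde u(z)=k$.
\end{proof}

\subsection{Points of Positive Density}

The structure theorem of~\cite{DOW03} cannot be applied yet, since we do not know that the kinetic defect is a measure. We first repeat a part of its blow-up analysis for the distribution $m_z$.

\begin{lemma}\label{lem:jump}
For $\lambda$-a.e.\ $z\in Z$ the mean oscillation $\beta(z,r)$ does not tend to $0$ with $r$. Moreover, there are $0\le v^-<v^+\le1$ and $\xi\in\R^n\setminus\{0\}$ such that
\begin{equation}\label{eq:profile}
m_z(\psi)=\int_{v^-}^{v^+}\psi(v)\,\xi\cdot\big(F(v)-F(v^-)\big)\dx v\qquad\text{for all smooth }\psi.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:jump}]
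\textbf{1.} A measure which is the divergence of a bounded field vanishes on $\Hd$-null sets. Hence $\lambda\ll\Hd$. By~\cite[Theorem~2.56]{AFP}, the set $Z$ is $\sigma$-finite for $\Hd$, and $\limsup_{r\to0}\Theta(z,r)<\infty$ for $\Hd$-a.e.\ $z$. In particular $\Ln(Z)=0$. Thus $\lambda$-a.e.\ $z\in Z$ satisfies~\eqref{eq:mz} and
\[
\limsup_{r\to0}\Theta(z,r)<\infty,\qquad\int_{B_r(z)}|g|=o(r^d),\qquad m_z(1)=1 .
\]
Fix such a point. Along a suitable sequence $r\to0$, the measures $r^{-d}\lambda(z+r\,\cdot)$ converge to a measure $\omega\ne0$ on $\R^n$. By Lemma~\ref{lem:measure}, Murat's lemma and Recall~\ref{rec:comp}, we may assume that $u(z+r\,\cdot)\to w$ in $L^1_{\rm loc}$. By~\eqref{eq:mz},
\begin{equation}\label{eq:split}
-\ddiv Q_\eta(w)=m_z(\eta'')\,\omega\qquad\text{for every smooth }\eta .
\end{equation}
The choice $\eta=v^2/2$ shows that $w$ is not constant, which is the first claim. It also shows that $\omega(B_\rho(y))\le C\rho^d$ for every ball.

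\textbf{2.} We test~\eqref{eq:split} with a function $\varphi$ such that $\int\varphi\dx\omega=1$. This gives
\begin{equation}\label{eq:tau}
m_z(\eta'')=-\int_0^1\eta'(v)\tau(v)\dx v,\qquad\tau(v)\defeq-\int a(v)\cdot\nabla\varphi\,\one_{\{w>v\}}\dx y .
\end{equation}
The function $\tau$ is bounded, is not a.e.\ zero, and has integral zero. Since $\eta'$ is arbitrary, \eqref{eq:split} becomes
\begin{equation}\label{eq:level}
a(v)\cdot\nabla\one_{\{w>v\}}=\tau(v)\,\omega\qquad\text{for a.e.\ }v\in(0,1).
\end{equation}
By Assumption~\ref{ass} there are levels $v_1>\dots>v_n$ at which~\eqref{eq:level} holds, such that $\tau(v_i)\ne0$ and the vectors $e_i\defeq a(v_i)/\tau(v_i)$ form a basis. The function $\one_{\{w>v_i\}}$ is nondecreasing in the direction $e_i$. As in~\eqref{eq:chainchar}, for every $e$ in the open cone $\mathcal C\defeq\{\sum t_ie_i:t_i>0\}$ we have
\[
\one_{\{w>v_1\}}(y)\le\one_{\{w>v_n\}}(y+e)\qquad\text{for a.e.\ }y .
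\]
Let $y_0\in\supp\omega$. By~\eqref{eq:level}, the set $\{w>v_1\}$ has positive measure in every neighbourhood of $y_0$. Hence $w>v_n$ a.e.\ in $y_0+\mathcal C$, and~\eqref{eq:level} shows that $\omega$ vanishes there. Consequently $\supp\omega$ is contained in a Lipschitz graph, and $\omega$ has a bounded density with respect to $\Hd$ on it.

\textbf{3.} We blow up once more, at a point where $\omega$ has an approximate tangent plane $\nu^\perp$ and density $\vartheta>0$; see~\cite[Theorem~2.83]{AFP}. Compactness holds as in Step 1. We obtain a function, still called $w$, which satisfies~\eqref{eq:level} with the same $\tau$ and with $\omega=\vartheta\Hd\res\nu^\perp$.

For a.e.\ $v$ we have $a(v)\cdot\nu\ne0$. Along almost every line of direction $a(v)$, the function $\one_{\{w>v\}}$ is then constant on each side of $\nu^\perp$. Its jump towards $\{y\cdot\nu>0\}$ equals
\[
j(v)\defeq\frac{\vartheta\,\tau(v)}{a(v)\cdot\nu}.
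\]
Thus $j(v)\in\{-1,0,1\}$, and $j(v)=\pm1$ exactly when $\{w>v\}=\{\pm y\cdot\nu>0\}$ up to a null set. The superlevel sets are nested, so only one sign occurs, and it occurs on an interval $(v^-,v^+)$. Replacing $\nu$ by $-\nu$ if necessary, we conclude that $\tau=\vartheta^{-1}(a\cdot\nu)\one_{(v^-,v^+)}$. Since $\int\tau=0$, an integration by parts in~\eqref{eq:tau} gives~\eqref{eq:profile} with $\xi=\nu/\vartheta$.
\end{proof}

The density in~\eqref{eq:profile} may change sign. However, \eqref{eq:pos} makes its negative part small, uniformly in the size of the jump.

\begin{lemma}\label{lem:almost}
There is $N_1\in\N$ with the following property. Let $0\le v^-<v^+\le1$, $\xi\ne0$ and $\sigma\defeq\xi\cdot(F-F(v^-))$. If $\int_{v^-}^{v^+}\pi^2\sigma\ge0$ for all polynomials $\pi$ of degree at most $N_1$, then
\[
\int_{v^-}^{v^+}|\sigma|\le2\int_{v^-}^{v^+}\sigma .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:almost}]
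Let $k\defeq v^-$ and $h\defeq v^+-v^-$. The function $s\mapsto\sigma(k+hs)$ on $[0,1]$ is a positive multiple of
\[
\hat\sigma(s)\defeq\int_0^s\zeta\cdot b_{k,h},\qquad\zeta\defeq\frac{M_{k,h}\xi}{|M_{k,h}\xi|}.
\]
By Lemma~\ref{lem:b}, these functions form a precompact subset of $C^1([0,1])$ whose closure does not contain $0$. Suppose that the statement fails for every $N_1$. In the limit we find $\hat\sigma\ne0$ such that $\int_0^1|\hat\sigma|\ge2\int_0^1\hat\sigma$, and $\int_0^1\pi^2\hat\sigma\ge0$ for all polynomials $\pi$. The second property forces $\hat\sigma\ge0$, which contradicts the first.
\end{proof}

\subsection{Proof of the Main Results}

We can now use the structure theorem for quasi-solutions, a class which allows for sources.

\begin{recall}[\cite{DOW03}, see also~\cite{COW,Mar}]\label{rec:dow}
Let $a$ be smooth, with $\{\zeta\cdot a=0\}$ a null set for every $\zeta\ne0$. Suppose that $u$ is bounded and that $a(v)\cdot\nabla_z\one_{\{0<v<u\}}$ is the $v$-derivative of a Radon measure. Then there is a countably $\Hd$-rectifiable set $J$ such that $u$ has vanishing mean oscillation at every point outside $J$, and has strong traces on both sides at $\Hd$-a.e.\ point of $J$.
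\end{recall}

\begin{proof}[Proof of Theorem~\ref{thm:chain}]
Let $N\defeq\max\{N_0,2p,2N_1+1\}$. As explained before~\eqref{eq:EN}, it suffices to argue in $B_1$.

\textbf{1.} By~\eqref{eq:pos} and Lemmas~\ref{lem:diffuse}, \ref{lem:jump} and~\ref{lem:almost}, for $\lambda$-a.e.\ $z$ the functional $m_z$ is a measure of total variation at most $2m_z(1)$. By~\eqref{eq:mz} and Lemma~\ref{lem:measure}, we have $\mu_\eta=m_z(\eta'')\lambda$ for smooth $\eta$. In particular $\mu=m_z(1)\lambda$. Hence $|\mu_\eta|\le2\norm{\eta''}_{L^\infty}\mu$. Both the identity and the bound extend to $\eta\in C^2([0,1])$ by approximation. The identity is the weak form of~\eqref{eq:kin} with $m\defeq\lambda\otimes m_z$. This proves (i).

\textbf{2.} Since $g\,\delta_{\{v=u\}}=\partial_v(g\one_{\{v>u\}})$, Recall~\ref{rec:dow} applies. The mean oscillation does not vanish at a jump point. Thus $J_u\subset J$, and $J_u$ is rectifiable.

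On $J$, the divergence of $Q_\eta(u)$ is the jump of its normal trace times $\Hd$. At $\Hd$-a.e.\ point of $J\setminus J_u$ the two traces of $u$ agree, so $\mu(J\setminus J_u)=0$. On $J_u$ we get
\[
\mu_\eta\res J_u=-\Big(\int_{u^-}^{u^+}\eta'\sigma'\dx v\Big)\Hd\res J_u .
\]
The choice $\eta(v)=v$ shows that $\sigma(u^+)=0$ at $\Hd$-a.e.\ point of $J_u$. An integration by parts then gives the second term of~\eqref{eq:chain}.

\textbf{3.} By Lemma~\ref{lem:jump}, $\lambda$-a.e.\ point of $Z$ belongs to $J$. Therefore $\mu(Z\setminus J_u)=0$. Moreover, $m_z(1)>0$ for $\mu$-a.e.\ $z$. By Lemma~\ref{lem:diffuse}, $\mu$-a.e.\ $z\notin J_u$ is then a Lebesgue point of $u$, with $m_z=m_z(1)\delta_{\tilde u(z)}$. This completes the proof of (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $N$ as in Theorem~\ref{thm:chain}. If $u$ is $N$-admissible and satisfies~\eqref{eq:chord} $\Hd$-a.e.\ on $J_u$, then both terms in~\eqref{eq:chain} are nonnegative for every convex $\eta$.

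Conversely, an entropy solution is $N$-admissible. Restrict~\eqref{eq:chain} to $J_u$, and let $\eta''$ range over a countable dense set of nonnegative continuous functions. This gives $\sigma\ge0$ at $\Hd$-a.e.\ point of $J_u$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In case (i) the set $J_u$ is empty, and Theorem~\ref{thm:main} applies.

In case (ii) the solution is $N$-admissible and $\mu=0$. By Theorem~\ref{thm:chain}(i), every $\mu_\eta$ vanishes. If $g$ is bounded, then $\Phi_\lambda(z,r)\le C(1+\norm{g}_{L^\infty})r$. By~\eqref{eq:beta} and Campanato's criterion, $u$ is locally H\"older continuous with exponent $2/p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} G.~Alberti, S.~Bianchini and L.~Caravenna, \emph{Eulerian, Lagrangian and broad continuous solutions to a balance law with non-convex flux I}, J. Differential Equations 261 (2016), 4298--4337.

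\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{ACCM} F.~Ancona, L.~Caravenna, A.~J.~Cliffe and E.~Marconi, \emph{On the regularity of continuous solutions to multidimensional scalar conservation laws with $L^\infty$ source}, arXiv:2509.00977 (2025).

\bibitem{CC} G.~Cao and G.-Q.~G.~Chen, \emph{Minimal entropy conditions for scalar conservation laws with general convex fluxes}, Quart. Appl. Math. 81 (2023), 567--598.

\bibitem{Cheng} J.~Cheng, \emph{$L^2$-stability and minimal entropy conditions for scalar conservation laws with concave-convex fluxes}, arXiv:2411.03578 (2024).

\bibitem{COW} G.~Crippa, F.~Otto and M.~Westdickenberg, \emph{Regularizing effect of nonlinearity in multidimensional scalar conservation laws}, in Transport Equations and Multi-D Hyperbolic Conservation Laws, Lect. Notes Unione Mat. Ital. 5, Springer, 2008, 77--128.

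\bibitem{Daf} C.~M.~Dafermos, \emph{Continuous solutions for balance laws}, Ric. Mat. 55 (2006), 79--91.

\bibitem{DOW03} C.~De~Lellis, F.~Otto and M.~Westdickenberg, \emph{Structure of entropy solutions for multi-dimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 170 (2003), 137--184.

\bibitem{DOW04} C.~De~Lellis, F.~Otto and M.~Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004), 687--700.

\bibitem{KV} S.~G.~Krupa and A.~F.~Vasseur, \emph{On uniqueness of solutions to conservation laws verifying a single entropy condition}, J. Hyperbolic Differ. Equ. 16 (2019), 157--191.

\bibitem{Kru} S.~N.~Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Mat. Sb. 81 (1970), 228--255.

\bibitem{LeF} P.~G.~LeFloch, \emph{Hyperbolic Systems of Conservation Laws. The Theory of Classical and Nonclassical Shock Waves}, Birkh\"auser, 2002.

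\bibitem{LPT} P.-L.~Lions, B.~Perthame and E.~Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. 7 (1994), 169--191.

\bibitem{Mar} E.~Marconi, \emph{On the structure of weak solutions to scalar conservation laws with finite entropy production}, Calc. Var. Partial Differential Equations 61 (2022); arXiv:1909.07257.

\bibitem{Mur} F.~Murat, \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$}, J. Math. Pures Appl. 60 (1981), 309--322.

\bibitem{Pan94} E.~Yu.~Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy}, Math. Notes 55 (1994), 517--525.

\bibitem{Pan10} E.~Yu.~Panov, \emph{Existence and strong pre-compactness properties for entropy solutions of a first-order quasilinear equation with discontinuous flux}, Arch. Ration. Mech. Anal. 195 (2010), 643--673.

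\bibitem{Ser18} D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Ser19} D.~Serre, \emph{Compensated integrability. Applications to the Vlasov--Poisson equation and other models of mathematical physics}, J. Math. Pures Appl. 127 (2019), 67--88.

\bibitem{SS} D.~Serre and L.~Silvestre, \emph{Multi-dimensional Burgers equation with unbounded initial data: well-posedness and dispersive estimates}, Arch. Ration. Mech. Anal. 234 (2019), 1391--1411.

\bibitem{Sil} L.~Silvestre, \emph{Oscillation properties of scalar conservation laws}, Comm. Pure Appl. Math. 72 (2019), 1321--1348.

\bibitem{Vol} A.~I.~Vol'pert, \emph{The spaces $BV$ and quasilinear equations}, Mat. Sb. 73 (1967), 255--302.

\end{thebibliography}

\end{document}
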